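\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Log}{\operatorname{Log}}

\title{Many independent small points from the ideal numbers of CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article is about the question: ``How many multiplicatively independent
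numbers of Weil height at most $\varepsilon$ can lie in one number field of degree $D$?''
If the higher-dimensional Lehmer conjecture of Amoroso and David held in dimension $r$
with a constant $c^r$, the answer for small $\varepsilon$ would be $O(\log D)$.
Our main theorem produces $D^{\varepsilon/300}$ such numbers, and it shows that the
constant of the conjecture is at most $(C/r)^r$.
Both orders of magnitude are optimal for radicals over a field that contains all roots
of unity and has the Bogomolov property.
The numbers are ideal numbers of CM fields of bounded root discriminant.
We also show that the logarithmic bound fails for algebraic integers of small house,
and for groups in which no element loses degree on being raised to a power.
\end{abstract}

\section{Introduction}
Let $h$ be the absolute logarithmic Weil height. Our subject is the following problem:
``For a small $\varepsilon>0$, let $r(\varepsilon,D)$ be the largest number of
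multiplicatively independent elements of height at most $\varepsilon$ in a number field of
degree at most $D$. Is $r(\varepsilon,D)=O(\log D)$?''

(a) Lehmer's conjecture asks for a bound $h(\alpha)\ge c/[\Q(\alpha):\Q]$ when
$\alpha\neq 0$ is not a root of unity. To state its counterpart in dimension $r$, set
\[
c(r)=\inf\ [\Q(\alpha_1,\dots,\alpha_r):\Q]\;h(\alpha_1)\cdots h(\alpha_r),
\]
where $\alpha_1,\dots,\alpha_r$ run over multiplicatively independent algebraic numbers.
Amoroso and David \cite{AD} conjectured that $c(r)>0$ (see also \cite[Conjecture 4.3]{Wld}),
and they proved the corresponding inequality up to a logarithmic factor.
In the explicit form due to Amoroso and Viada \cite{AV}, it reads
\[
h(\alpha_1)\cdots h(\alpha_r)\ \ge\ D^{-1}\,(1050\,r^5\log 3D)^{-r^2(r+1)^2},
\qquad D=[\Q(\alpha_1,\dots,\alpha_r):\Q].
\]

The dependence on $r$ matters as soon as $r$ grows with $D$. This happens for the conjugates
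of a generator of a Galois extension of $\Q$. Amoroso and Masser \cite{AM} used
multiplicatively independent conjugates to bound the height of such a generator below by
$c(\eta)D^{-\eta}$, and Smyth has asked whether an absolute bound holds.

The standard examples $2^{1/m},3^{1/m},5^{1/m},\dots$ suggest that each new small point
multiplies the degree by at least a constant times $1/\varepsilon$. The precise form of this
expectation is an inequality $c(r)\ge c^r$ with an absolute $c>0$. It would give
$r(\varepsilon,D)\le \log D/\log (c/\varepsilon)$ for $\varepsilon<c$.
Some restriction on $\varepsilon$ is necessary, since cyclotomic fields have many independent
units of bounded height. In the other direction, the counting theorem of Loher and Masser
\cite{LM} gives $r(\varepsilon,D)\ll D(\log D)e^{2\varepsilon D}$.

(b) We answer the problem in the negative. The results are as follows.

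(i) For each $\varepsilon\in(0,1]$ and all large $D$ we have
$r(\varepsilon,D)\ge D^{\varepsilon/300}$, even if only Galois CM fields are allowed.
Moreover $c(r)\le (10^{128}/r)^r$ for all $r$.

(ii) Consider only numbers having a power in a fixed field that contains all roots of unity
and has the Bogomolov property. Our examples are of this kind. For such numbers both bounds in (i)
are optimal apart from the numerical constants.

(iii) There are also $D^{c\varepsilon/\log(2/\varepsilon)}$ independent algebraic
\emph{integers} all of whose conjugates have absolute value at most $e^{\varepsilon}$.
And there are $D^{c\varepsilon/\log\log D}$ independent numbers of height at most
$\varepsilon$ that generate a group in which $\Q(\gamma^j)=\Q(\gamma)$ for all $\gamma$ and
all $j\ge1$. So the logarithmic bound cannot be restored by excluding radicals.

We do not prove a matching upper bound for arbitrary algebraic numbers.
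The positivity of $c(r)$ and Smyth's question remain open.

Section 2 provides ideal numbers and a class field tower. Section 3 contains the main theorem,
which gives (i) and (ii). The two refinements (iii) are proved in Section 4.
Section 5 illustrates the construction with cyclotomic fields.

The closest earlier work is that of Amoroso and Dvornicich \cite{ADv1}, \cite{ADv2}.
They computed the height of a generator $b/\bar b$ of a power of $\fp/\bar\fp$ in a CM field,
and deduced lower bounds for the exponent of the class group.
Amoroso \cite{A} discusses height bounds in higher dimension together with their applications to
class groups. This link between class groups and small points is theirs. We use it in the
opposite direction, starting from fields with small class number.
The adjunction of ideal numbers is classical \cite{Hck}.
CM fields $F(i)$, with $F$ in a class field tower with split primes, also supply the numbers
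of absolute value one in the recent work on unit distances \cite{OAI}.

\section{Ideal numbers and class field towers}
\subsection{Ideal numbers of a CM field}
For a number field $K$ of degree $n$, we write $\Delta_K$ for the discriminant,
$\rd(K)=|\Delta_K|^{1/n}$ for the root discriminant and $h_K$ for the class number.
For $R\ge 1$ we have
\begin{equation}\label{eq:ideals}
\#\{\fa\subset\Oo_K:\ 0<\Nm\fa\le R^{n/2}\}\le R^n\zeta_K(2)\le R^n\zeta(2)^n\le (2R)^n .
\end{equation}
Every ideal class contains an integral ideal of norm at most $|\Delta_K|^{1/2}$. Hence
\begin{equation}\label{eq:h}
h_K\le (2R)^n\qquad\text{if }\rd(K)\le R .
\end{equation}

\begin{df}
An algebraic number $\alpha$ is an {\bf ideal number} of a fractional ideal $\fa$ of $K$ if
$\alpha$ generates the extension of $\fa$ to $K(\alpha)$.
We call $\alpha$ {\bf unimodular} if all its complex conjugates have absolute value $1$.
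\end{df}

Let $K$ be a CM field with maximal real subfield $F$. Complex conjugation $a\mapsto\bar a$
commutes with all embeddings of $K$, so $a/\bar a$ is unimodular for $a\in K^\times$.
Let $C$ be the quotient of the class group of $K$ by the classes of ideals coming from $F$.

\begin{prop}\label{prop:ideal}
(i) There is an extension $L/K$ with $[L:K]\le |C|\le h_K$ that contains a unimodular ideal
number of $\fa/\bar\fa$ for every fractional ideal $\fa$ of $K$. Each of these numbers has a
power in $K$.

(ii) If $K/\Q$ is Galois, then $L$ lies in a CM field $N$ that is Galois over $\Q$ and satisfies
$[N:K]\le h_K^2$.
\end{prop}
\begin{proof}
(i) Write $C$ as a product of $t$ cyclic groups of orders $e_1,\dots,e_t\ge2$, generated by the
classes of integral ideals $\fb_1,\dots,\fb_t$ of norm at most $|\Delta_K|^{1/2}$.
Then $\fb_i^{e_i}=(b_i)\fc_i$, where $\fc_i$ comes from $F$. Set
\begin{equation}\label{eq:xi}
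u_i=b_i/\bar b_i,\qquad x_i=u_i^{1/e_i},\qquad L=K(x_1,\dots,x_t),
\end{equation}
with any choice of the roots. Then $x_i$ is a unimodular ideal number of $\fb_i/\bar\fb_i$,
and $[L:K]\le e_1\cdots e_t=|C|$.
Any $\fa$ can be written as $(a)\,\fc\prod\fb_i^{k_i}$ with $\fc$ coming from $F$ and
$0\le k_i<e_i$. The number
\begin{equation}\label{eq:alpha}
\alpha_\fa=v_\fa\prod_{i=1}^t x_i^{k_i},\qquad v_\fa=a/\bar a\in K,
\end{equation}
has the required properties.

(ii) Let $e$ be the exponent of $C$ and $w$ the number of roots of unity in $K$.
Set $N=L(\mu_{ew})$, so that $[N:L]\le e$. Let $\sigma\in\Gal(\Qbar/\Q)$.
The numbers $\sigma x_i$ and $\alpha_{\sigma\fb_i}$ are unimodular ideal numbers of the same ideal.
By Kronecker's theorem their quotient is a root of unity. Its $e$-th power lies in $K$, so it
belongs to $\mu_{ew}$. Hence $\sigma x_i\in N$, and $N/\Q$ is Galois.
Finally $N$ is generated over $K$ by unimodular numbers, and under every embedding complex
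conjugation inverts them. So $N$ is a CM field.
\end{proof}

If $\fp$ is a prime of $K$ with $\fp\ne\bar\fp$, only the places above $\bar\fp$ contribute
to the height of $\alpha_\fp$. Thus
\begin{equation}\label{eq:height}
h(\alpha_\fp)=\frac{\log \Nm\fp}{[K:\Q]} .
\end{equation}

\begin{df}
A set $P$ of primes of a CM field is {\bf unpaired} if $\bar\fp\notin P$ for all $\fp\in P$.
\end{df}

If $P$ is unpaired and $\fp,\fp'\in P$, then $\alpha_\fp$ has nonzero valuation above $\fp'$
exactly when $\fp=\fp'$. So the $\alpha_\fp$ $(\fp\in P)$ are multiplicatively independent.
Note that the field $L$ does not depend on $P$.

\subsection{A tower with a completely split prime}
We use the theorem of Golod and Shafarevich \cite{GS} in the following form
(see \cite[\S5]{TV}).

\paragraph{[Towers with split primes].}
Let $k$ be a number field and $S$ a finite set of its finite primes. Let $\rho$ be the $2$-rank
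of the $S$-class group of $k$, and let $u$ be the $\mathbf F_2$-dimension of the group of
$S$-units modulo squares. If $\rho\ge 2+2\sqrt{u+1}$, then the maximal pro-$2$ extension of $k$
that is unramified at all finite and infinite places and is completely split at $S$ is infinite.

\medskip
For the rest of the article we fix
\[
m=5\cdot13\cdot17\cdot29\cdot37\cdot41\cdot53\cdot61\cdot73=11472932050385,
\qquad R_0=4\sqrt{5m}.
\]
We have $3R_0<10^8$.

\begin{prop}\label{prop:tower}
For every $j\ge1$ there is a totally real field $F_j$, Galois over $\Q$ and of degree $2^j$,
with $\rd(F_j)=\sqrt m$. It has exactly $2^{j-1}$ primes above $5$, each of norm $5$.
\end{prop}
\begin{proof}
Let $k=\Q(\sqrt m)$, and let $S$ consist of the unique prime of $k$ above $5$.
All nine prime factors of $m$ are congruent to $1$ modulo $4$. So the totally real field
$\Q(\sqrt5,\sqrt{13},\dots,\sqrt{73})$ is unramified over $k$, and the class group of $k$ has
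$2$-rank at least $8$. Hence $\rho\ge7$, while $u=3$. The extension $\Omega/k$ in the above
theorem is therefore infinite.

By maximality $\Omega$ is Galois over $\Q$, and $\Gal(\Omega/\Q)$ is an infinite pro-$2$ group.
It has a descending chain of open normal subgroups, starting with $\Gal(\Omega/k)$, each of index
$2$ in the preceding one. Their fixed fields are the required $F_j$.
\end{proof}

\begin{rem}\label{rem:degree}
Let $K$ be a Galois CM field of degree $n$ with $\rd(K)\le R_0$. By (\ref{eq:h}), the field $N$
of Proposition \ref{prop:ideal} satisfies
\[
[N:\Q]\le n(2R_0)^{2n}\le(3R_0)^{2n}\le 10^{16n}.
\]
\end{rem}

\section{The number of independent small points}
In view of (\ref{eq:height}), we need exponentially many primes of norm at most
$e^{\varepsilon n}$ in a field of degree $n$. This bound is a small power of the discriminant,
so the effective prime ideal theorem does not apply to the field itself.
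We shall apply it to a subfield of degree $O(\log n)$.

\paragraph{[The effective prime ideal theorem]} (\cite[Theorems 1.3 and 1.4]{LO}, \cite{Stk}).
Let $K\ne\Q$ be Galois over $\Q$ of degree $n$, and let $\pi_K(x)$ be the number of its primes of
norm at most $x$. If $\log x\ge10n(\log|\Delta_K|)^2$, then
\[
|\pi_K(x)-\operatorname{Li}(x)|\le \operatorname{Li}(x^\beta)
+c_1x\exp\bigl(-c_2\sqrt{(\log x)/n}\bigr).
\]
The first term on the right occurs only if $\zeta_K$ has an exceptional zero $\beta$, and then
\[
1-\beta\ge\min\{(4\log|\Delta_K|)^{-1},\ c_3/\rd(K)\}.
\]
Here $c_1,c_2,c_3$ are positive absolute constants.

\medskip
Suppose that $\rd(K)\le R_0$, that $n$ is large, and that $\log x\ge n^4$. Then the theorem applies.
We have $1-\beta\gg(\log x)^{-1/4}$ and $(\log x)/n\ge(\log x)^{3/4}$, and at most $n\sqrt x$ of
the primes counted have degree greater than one. Consequently, for $n$ larger than an absolute
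constant,
\begin{equation}\label{eq:pit}
\#\{\fp:\ \Nm\fp\le x,\ \Nm\fp\text{ is an odd prime}\}\ \ge\ \frac{x}{2\log x}
\qquad(\log x\ge n^4).
\end{equation}

\begin{prop}\label{prop:K}
For every sufficiently large $k$ there is a CM field $K$, Galois over $\Q$ and of degree $n=2^k$,
with the following properties.

(i) $\rd(K)\le R_0$, and the local degrees of $K$ at $5$ are at most $8$.

(ii) If $\log x\ge(8k)^4$, then $K$ has an unpaired set of at least $\sqrt x$ primes of norm at
most $x^2$.
\end{prop}
\begin{proof}
Choose $j$ with $2k\le 2^j<4k$. Set $E=F_j$ and $d=2^j$, and let $S$ be the set of the $d/2$
primes of $E$ above $5$. The $S$-units modulo squares form a subspace of $E^\times/E^{\times2}$
of dimension $d+d/2$. There are $d$ sign conditions, so the totally positive classes form a
subspace $V$ of dimension at least $d/2\ge k$.

The $2$-group $\Gal(E/\Q)$ acts on $V$, and hence it preserves a complete flag. Let $W\subset V$ be
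a stable subspace of dimension $k-1-j$. Then $F=E(\sqrt W)$ is totally real, Galois over $\Q$,
and of degree $2^{k-1}$. Set $K=F(i)$.

(i) The extension $K/E$ is abelian of exponent $2$, and each of its quadratic subextensions is
generated by the square root of an $S$-unit. So the finite part of the conductor of each character
divides $\mathfrak f=4\prod_{\fq\in S}\fq$. The conductor-discriminant formula gives
\[
\rd(K)\le\rd(E)\,(\Nm\mathfrak f)^{1/d}=\sqrt m\cdot4\sqrt5=R_0 .
\]
The completions of $E$ at $5$ are quadratic over $\Q_5$, and each has four square classes.
This gives the bound $8$.

(ii) Apply (\ref{eq:pit}) to the Galois field $K_0=E(i)\subset K$, whose degree lies between $4k$
and $8k$. A prime counted there lies above a rational prime that splits in $\Q(i)$, so it differs
from its complex conjugate. Hence $K_0$ has an unpaired set of at least
$x/(4\log x)\ge\sqrt x$ primes of norm at most $x$.
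Choose a prime of $K$ above each of them. The new set is again unpaired. Since $\Gal(K/K_0)$ has
exponent $2$, the relative residue degrees are at most $2$.
\end{proof}

Recall that a field $B\subset\Qbar$ has the \emph{Bogomolov property} with constant $b>0$ if
$h(\gamma)\ge b$ for every $\gamma\in B^\times$ that is not a root of unity.
Let $T$ be the compositum of all Galois number fields whose local degrees at $5$ are at most $8$,
and set
\[
B_0=T(\mu_\infty).
\]
By \cite[Theorem 1.5]{ADZ}, a Galois extension of $\Q$ has the Bogomolov property if the fixed
field of the center of its Galois group has bounded local degrees at some prime.
Now $\Q_5$ has only finitely many extensions of degree at most $8$, so $T$ has bounded local degrees
at $5$. Also $\Gal(B_0/T)$ is central in $\Gal(B_0/\Q)$. So $B_0$ has the Bogomolov property.

\begin{thm}\label{thm:main} {\rm (Main Theorem)}

(I) There is an absolute constant $D_0$ with the following property. Let $D\ge D_0$ and
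\[
\frac{(\log\log D)^5}{\log D}\le\varepsilon\le1 .
\]
Then some Galois CM field of degree at most $D$ contains at least $D^{\varepsilon/300}$
multiplicatively independent numbers of height at most $\varepsilon$.

(II) For every $r\ge1$, some Galois CM field of degree at most $10^{128r}$ contains $r$
multiplicatively independent numbers that are conjugate over $\Q$ and have height at most
$(\log5)/(4r)$. In particular $c(r)\le(10^{128}/r)^r$.

(III) Each number in (I) and (II) can be taken to have a power in $B_0$.
Conversely, let $B$ be a field that contains all roots of unity and has the Bogomolov property with
constant $b$. Let $\alpha_1,\dots,\alpha_r$ be multiplicatively independent elements of a number
field of degree at most $D$, each having a power in $B$. Then
\[
h(\alpha_1)\cdots h(\alpha_r)\ge\frac{b^r}{r!\,D}\ge\frac{(b/r)^r}{D}.
\]
If moreover $h(\alpha_i)\le\varepsilon\le b/4$ for all $i$, then
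\[
r\le\frac{b}{2\varepsilon}\,D^{4\varepsilon/b}.
\]
\end{thm}

\begin{rem}
Thus, among numbers with a power in $B_0$, the maximal rank is $D^{\Theta(\varepsilon)}$ for small
fixed $\varepsilon$ and large $D$, and the $r$-th root of the best constant in the Amoroso--David
inequality has exact order $1/r$. The constants $300$ and $128$ have not been optimized.
\end{rem}

\begin{proof}
(I) Let $n=2^k$ be the largest power of $2$ with $10^{16n}\le D$. Then
\[
n>\frac{\log D}{32\log 10}>\frac{\log D}{74}.
\]
Take $K$ from Proposition \ref{prop:K} and $N$ from Proposition \ref{prop:ideal}.
By Remark \ref{rem:degree} we have $[N:\Q]\le D$.

Set $x=e^{\varepsilon n/2}$. Then $\log x\ge(\log\log D)^5/148$, whereas $k=O(\log\log D)$.
So $\log x\ge(8k)^4$ if $D_0$ is large. Let $P$ be the set given by
Proposition \ref{prop:K} (ii). The numbers $\alpha_\fp\in N$ $(\fp\in P)$ are multiplicatively
independent, and by (\ref{eq:height}) their heights are at most $2(\log x)/n=\varepsilon$.
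Their number is at least $e^{\varepsilon n/4}\ge D^{\varepsilon/300}$.

(II) Choose $j$ with $r\le2^{j-1}<2r$, and set $K=F_j(i)$. Its degree $n=2^{j+1}$ satisfies
$4r\le n<8r$, and $\rd(K)\le2\sqrt m\le R_0$. So $[N:\Q]\le10^{128r}$.

Since $5$ splits in $\Q(i)$, the primes of $K$ above $5$ have norm $5$ and form $2^{j-1}$ complex
conjugate pairs. They are permuted transitively by $\Gal(N/\Q)$. Fix one of them, $\fp$, and choose
$\sigma_1,\dots,\sigma_r\in\Gal(N/\Q)$ such that the $\sigma_i\fp$ are distinct and form an unpaired
set. Then $\sigma_i\alpha_\fp$ is an ideal number of $\sigma_i\fp/\overline{\sigma_i\fp}$.
These $r$ conjugates are multiplicatively independent, and their height is
$(\log5)/n\le(\log5)/(4r)$.

(III) The fields $K$ used above lie in $T$. With Proposition \ref{prop:ideal} (i), this gives the
first assertion. For the converse, write $\alpha^\lambda=\prod\alpha_i^{\lambda_i}$ and set
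\[
\Lambda=\{\lambda\in\Z^r:\ \alpha^\lambda\in B\}.
\]
Since $B$ contains all roots of unity, Kummer theory gives
\[
(\Z^r:\Lambda)=[B(\alpha_1,\dots,\alpha_r):B]\le D .
\]
If $\lambda\in\Lambda$ is nonzero, then $\alpha^\lambda$ is not a root of unity. Hence
\begin{equation}\label{eq:min}
\sum_i|\lambda_i|\,h(\alpha_i)\ge h(\alpha^\lambda)\ge b .
\end{equation}
So the convex body $\sum|\lambda_i|h(\alpha_i)<b$ contains no nonzero point of $\Lambda$.
Its volume is $(2b)^r/(r!\prod h(\alpha_i))$, and by Minkowski's theorem this is at most $2^rD$.
This is the first inequality.

For the second, let $s$ be the largest integer with $2s\varepsilon<b$. Then
$s\ge b/(2\varepsilon)-1\ge b/(4\varepsilon)\ge1$.
By (\ref{eq:min}), the vectors in $\Z_{\ge0}^r$ with coordinate sum $s$ are pairwise incongruent
modulo $\Lambda$. There are at least $r^s/s!\ge(r/s)^s$ of them. Hence
$r\le sD^{1/s}\le (b/2\varepsilon)D^{4\varepsilon/b}$.
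\end{proof}

\begin{rem}
The Hilbert class field of $K$ has degree $h_K$ over $K$, and it too makes every ideal of $K$
principal. It cannot take the place of $L$. Indeed, the Hilbert class fields of the fields $F_j(i)$
lie in the maximal unramified extension of $\Q(\sqrt m,i)$. That field has the Bogomolov property by
Jha and Thangadurai \cite[Corollary B]{JT}, whose proof rests on the spectral height theorem of
OpenAI. We do not use this fact.
\end{rem}

\section{Two refinements of the construction}
\subsection{Algebraic integers of small house}
The numbers $\alpha_\fp$ are not integral. To obtain integers we take ideal numbers of $\fp$ itself,
and we balance their absolute values by roots of units.
The first step below is the usual reduction of Arakelov divisors (see \cite{Sch}).
The second is a variant of a lattice argument of Rogers \cite{Rgr}.

\begin{prop}\label{prop:house}
Let $K$ be any number field of degree $n$ with $\rd(K)\le R$, and let $\delta>0$.
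There is an extension $L/K$ with
\[
[L:K]\le\bigl(4eR^2(1+\delta^{-1}\log R)\bigr)^n
\]
in which every fractional ideal $\fa$ of $K$ has an ideal number $\alpha$ satisfying
\[
\Bigl|\log|\tau\alpha|-\frac{\log\Nm\fa}{n}\Bigr|\le\delta
\qquad\text{for all embeddings }\tau:L\to\mathbf C .
\]
\end{prop}
\begin{proof}
Let $v$ run over the infinite places of $K$, with local degrees $n_v$ and ordinary absolute values
$|\cdot|_v$. Set $\Log a=(\log|a|_v)_v$ and $\mathbf 1=(1,\dots,1)$.
Let $H$ be the hyperplane $\sum n_vy_v=0$ with the maximum norm, and let
$\Lambda=\Log\Oo_K^\times$. This is a lattice in $H$.

(step 1) A subset of $H/\Lambda$ whose points have mutual distances at least $\delta/2$ has at most
\[
M=\bigl(2eR(1+\delta^{-1}\log R)\bigr)^n
\]
elements.

Indeed, let $y\in H$. By Minkowski's theorem there is a nonzero $a\in\Oo_K$ with
$|a|_v\le e^{y_v}\sqrt R$ for all $v$. Then $|\Nm a|\le R^{n/2}$, and the vector
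$z=y+\frac12(\log R)\mathbf 1-\Log a$ satisfies $z_v\ge0$ and $\sum n_vz_v\le\frac n2\log R$.
Attach to $y$ the ideal $(a)$ and the integer vector $(\lfloor 2z_v/\delta\rfloor)_v$.
By (\ref{eq:ideals}) there are at most $(2R)^n$ possible ideals. The integer vector has at most $n$
nonnegative coordinates, with sum at most $J=\lfloor n\delta^{-1}\log R\rfloor$. So it has at most
\[
\binom{J+n}{n}\le\bigl(e(1+\delta^{-1}\log R)\bigr)^n
\]
possible values. If $y$ and $y'$ have the same data, then $a/a'$ is a unit and
$y-y'=\Log(a/a')+(z-z')$ with $\|z-z'\|<\delta/2$. This proves the claim.

(step 2) There is a lattice $\Lambda'\supset\Lambda$ of index at most $M$ whose covering radius is
at most $\delta$.

Start from $\Lambda_0=\Lambda$. Suppose that $\Lambda_j$ has covering radius $\varrho>\delta$, and
take a point of $H$ at distance $\varrho$ from $\Lambda_j$. It lies within $\varrho/2$ of some
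$y\in\frac12\Lambda_j$. Then $y$ has distance at least $\varrho/2>\delta/2$ from $\Lambda_j$.
Set $\Lambda_{j+1}=\Lambda_j\cup(y+\Lambda_j)$.
By induction, every element of $\Lambda_j\setminus\Lambda$ has norm greater than $\delta/2$.
So (step 1) gives $2^j=(\Lambda_j:\Lambda)\le M$, and the process stops.

(step 3) We define $L$.

If some power $\gamma^f$ of an algebraic number $\gamma$ lies in $K^\times$, then $|\tau\gamma|$
depends only on the place of $K$ induced by $\tau$. So $\Log\gamma=f^{-1}\Log\gamma^f$ records all
these absolute values. Choose a basis $(\lambda_i)$ of $\Lambda'$ and integers $f_i\ge 1$ such that
$(f_i\lambda_i)$ is a basis of $\Lambda$. Let $\eta_i$ be an $f_i$-th root of a unit of $K$ with
logarithm vector $f_i\lambda_i$.
Next, write the class group of $K$ as a product of cyclic groups. For each factor, of order $g$ say,
take an ideal generating it and a $g$-th root of a generator of the $g$-th power of that ideal.
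Let $L$ be obtained by adjoining these roots and the $\eta_i$. Then $[L:K]\le h_KM$, and
(\ref{eq:h}) gives the stated bound.

Every $\fa$ has an ideal number $\gamma\in L$ with a power in $K$. The vector
$\Log\gamma-n^{-1}(\log\Nm\fa)\mathbf 1$ lies in $H$, so it is within $\delta$ of a point
$\sum k_i\lambda_i$ of $\Lambda'$. Take $\alpha=\gamma\prod\eta_i^{-k_i}$.
\end{proof}

\begin{thm}\label{thm:house}
There is an absolute $c>0$ with the following property. For $0<\varepsilon\le1$ and
$D\ge D_0(\varepsilon)$, some number field of degree at most $D$ contains at least
$D^{c\varepsilon/\log(2/\varepsilon)}$ multiplicatively independent algebraic integers, all of whose
conjugates lie in the annulus $e^{-\varepsilon}\le|z|\le e^{\varepsilon}$.
\end{thm}
\begin{proof}
Apply Proposition \ref{prop:house} with $\delta=\varepsilon/2$ to the field $K$ of degree $n=2^k$ in
Proposition \ref{prop:K}. We get $[L:\Q]\le(A/\varepsilon)^n$ with an absolute $A\ge2$.
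Take the largest $k$ for which $(A/\varepsilon)^n\le D$, so that
$n>\log D/(2\log(A/\varepsilon))$.
For large $D$ we may put $x=e^{\varepsilon n/4}$ in Proposition \ref{prop:K} (ii).
This gives at least $e^{\varepsilon n/8}$ distinct primes $\fp$ with
$\Nm\fp^{1/n}\le e^{\varepsilon/2}$. Their ideal numbers from Proposition \ref{prop:house} are
integral and multiplicatively independent, and their conjugates lie in the annulus.
\end{proof}

\subsection{Power-stable groups}
All the numbers constructed so far have a power in the much smaller field $K$.
We now remove this feature. The following term is taken from \cite{JT}.

\begin{df}
A number $\gamma\in\Qbar^\times$ is {\bf power-stable} if $\Q(\gamma^j)=\Q(\gamma)$ for all $j\ge1$.
Equivalently, if $\sigma\in\Gal(\Qbar/\Q)$ and $\sigma\gamma/\gamma$ is a root of unity, then
$\sigma\gamma=\gamma$. A group is power-stable if all its elements are.
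\end{df}

\begin{thm}\label{thm:stable}
There is an absolute $c>0$ with the following property. For $0<\varepsilon\le1$ and
$D\ge D_0(\varepsilon)$, some number field of degree at most $D$ contains at least
$D^{c\varepsilon/\log\log D}$ multiplicatively independent numbers of height at most $\varepsilon$
that generate a power-stable group.
\end{thm}
\begin{proof}
Let $K$ be the field of Proposition \ref{prop:K}, with $n=2^k$ large in terms of $\varepsilon$.
We keep the notation of (\ref{eq:xi}) and (\ref{eq:alpha}). All implied constants are absolute.
From $2^t\le h_K$ and (\ref{eq:h}) we get $t=O(n)$. Also $h(x_i)\le n^{-1}\log\Nm\fb_i=O(1)$.
The number $w$ of roots of unity in $K$ is $O(1)$, because the local degrees at $5$ are bounded.
We shall replace each radical $x_i$ by a root $\theta_i$ of a trinomial, in such a way that
$h(\theta_i/x_i)$ is very small.

(step 1) Auxiliary integers.

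By (\ref{eq:pit}) with $\log x=n^5$, there are $t$ distinct rational primes $\ell_1,\dots,\ell_t$
that split completely in $K$ and satisfy $\exp(n^4)<\ell_i\le\exp(n^5)$. The $u_j$ are units above
all of them. Choose a prime $\fl_i$ of $K$ above $\ell_i$, and set $Q=\ell_1\cdots\ell_t$.
Take $a_i\in\fl_i$ with $a_i\equiv1$ modulo every other prime of $K$ dividing $Q$. Then $a_i\ne0$.

By Minkowski's second theorem, $\Oo_K$ contains $n$ linearly independent elements whose conjugates
are at most $|\Delta_K|^{1/2}$ in absolute value. Reducing $a_i$ modulo $Q$ times the lattice they
span, we may assume
\[
h(a_i)\le\log(nQ|\Delta_K|^{1/2})=O(n^6).
\]

(step 2) The numbers $\theta_i$.

Set $M=n^9$ and
\[
f_i(X)=X^{e_iM}-u_i^M(X-a_i)\in K[X].
\]
At a finite place of $\Qbar$ where $u_i$ and $a_i$ are units, all roots of $f_i$ are units.
At a place above $\fl_i$, the polynomial reduces to $X(X^{e_iM-1}-u_i^M)$, so exactly one root is not
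a unit. Fix a place $\nu_i$ of $\Qbar$ above $\fl_i$, and let $\theta_i$ be the root that is not a unit
at $\nu_i$. It is nonzero.

Since $x_i^{e_iM}=u_i^M$, we have $(\theta_i/x_i)^{e_iM}=\theta_i-a_i$. Therefore
\[
e_iM\,h(\theta_i/x_i)\le h(\theta_i/x_i)+h(x_i)+h(a_i)+\log2 ,
\]
and so
\begin{equation}\label{eq:close}
e_i\,h(\theta_i/x_i)=O(n^{-3}).
\end{equation}
The field $L'=K(\theta_1,\dots,\theta_t)$ has degree at most $nh_KM^t\le\exp(A'n\log n)$, with an
absolute constant $A'$.

(step 3) The small points.

Let $P$ be the set of Proposition \ref{prop:K} (ii) for $x=\exp(\varepsilon n/4w)$.
Remove from $P$ the primes dividing one of the ideals $a_i\fb_i\bar\fb_i$. There are $O(n^8)$ of
these, so at least $\exp(\varepsilon n/10w)$ primes remain. For $\fp\in P$, write
$\alpha_\fp=v_\fp\prod x_i^{k_i}$ as in (\ref{eq:alpha}) and set
\[
\beta_\fp=\Bigl(v_\fp\prod_i\theta_i^{k_i}\Bigr)^w\in L'.
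\]
As $0\le k_i<e_i$, the formulas (\ref{eq:height}) and (\ref{eq:close}) give
$h(\beta_\fp)\le\varepsilon/2+O(n^{-2})\le\varepsilon$.
Above the primes of $P$, all $x_i$ and $\theta_i$ are units. So $\beta_\fp$ has the same valuations
there as $\alpha_\fp^w$, and the $\beta_\fp$ are multiplicatively independent.

(step 4) Power-stability.

An element of the group generated by the $\beta_\fp$ has the form
$\gamma=(v\prod\theta_i^{j_i})^w$, where $v\in K$ is a product of powers of the $v_\fp$.
The primes occurring in $(v_\fp)$ have norm less than $\exp(n^4)$, so $v$ is a unit above $Q$.
Suppose that $\sigma\gamma/\gamma$ is a root of unity.

If all $j_i$ vanish, then $\sigma v/v$ is a root of unity in $K$, and hence $\sigma\gamma=\gamma$.

Otherwise, take any $i$ with $j_i\ne0$. The number $v$ and the $\theta_l$ with $l\ne i$ are units at
every place above $\ell_i$, and so are their conjugates. Thus $\gamma$ is not a unit at $\nu_i$.
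The same then holds for $\sigma\gamma$, and hence for $\sigma\theta_i$.
So $\theta_i$ is not a unit at $\sigma^{-1}\nu_i$. By (step 2) this place must lie above $\fl_i$.
Therefore $\sigma$ fixes $\fl_i$, and it is the identity on $K$ because $\ell_i$ splits completely.
Now $\sigma\theta_i$ is a root of $f_i$ that is not a unit at $\nu_i$, so $\sigma\theta_i=\theta_i$.
This holds for every $i$ with $j_i\ne0$, and we conclude that $\sigma\gamma=\gamma$.

(step 5) Given $D$, take the largest $n=2^k$ with $\exp(A'n\log n)\le D$.
Then $n\gg\log D/\log\log D$, and (step 3) gives the required number of elements.
\end{proof}

\section{Examples from cyclotomic fields}
Let $K=\Q(\zeta_\ell)$, where $\ell$ is an odd prime. The class group of the real subfield injects
into that of $K$ \cite[Theorem 4.14]{Wsh}. So $|C|$ is the relative class number $h_\ell^-$.
By Proposition \ref{prop:ideal} and (\ref{eq:height}), each prime $p\equiv1\pmod\ell$ contributes
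$(\ell-1)/2$ numbers of height $(\log p)/(\ell-1)$. All of them lie in one field $L$ of degree at most
$(\ell-1)h_\ell^-$, and together they are multiplicatively independent.

\paragraph{Example 5.1}
For $\ell=23$ the class number is $3$. In $\Q(\sqrt{-23})$ the number $b=(3+\sqrt{-23})/2$ generates
the cube of a nonprincipal prime above $2$. This ideal stays nonprincipal in $K$, because
$[K:\Q(\sqrt{-23})]=11$ is prime to $3$. We have $b/\bar b=(-7+3\sqrt{-23})/16$. So
\[
L=\Q(\zeta_{23},x_1),\qquad 8x_1^6+7x_1^3+8=0 .
\]
This field contains $33$ independent unimodular numbers, eleven for each of the heights
\[
\frac{\log47}{22}=0.1750\cdots,\qquad\frac{\log139}{22}=0.2242\cdots,\qquad
\frac{\log277}{22}=0.2556\cdots .
\]

\paragraph{Example 5.2}
For $\ell=41$ we have $h_\ell^-=121$. The prime $p=83$ gives $20$ independent numbers of height
$(\log83)/40=0.1104\cdots$ in a field of degree at most $4840$.
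None of them lies in an abelian extension of $\Q$, where positive heights are at least
$(\log5)/12=0.1341\cdots$ by \cite{ADv1}.

\paragraph{Example 5.3}
Fix $\varepsilon$ and let $\ell\to\infty$. Set $D=(\ell-1)h_\ell^-$ and $x=e^{\varepsilon(\ell-1)}$.
We have $\log D\sim\frac14\ell\log\ell$ by \cite[Theorem 4.20]{Wsh}.
By the Siegel--Walfisz theorem, the number of primes $p\le x$ with $p\equiv1\pmod\ell$ is asymptotic
to $x/((\ell-1)\log x)$. So $L$ contains
\[
(1+o(1))\,\frac{x}{2\log x}=D^{(4+o(1))\varepsilon/\log\log D}
\]
independent numbers of height at most $\varepsilon$.
This already exceeds every power of $\log D$. The tower of Section 2.2 is what removes the factor
$\log\log D$ and gives the order $D^{\Theta(\varepsilon)}$ of the main theorem.

\end{document}
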